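\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{notation}{Notation}
\newcommand{\Av}{\mathcal A}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\sgn}{\operatorname{sgn}}
\title{The variance of the $k$-fold divisor function, and the eighth moment of Dirichlet $L$-functions, for almost all prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Keating, Rodgers, Roditty-Gershon and Rudnick conjectured an asymptotic formula for the variance of the divisor function $d_k(n)$ over the residue classes of a single prime $q$. On the Generalised Riemann Hypothesis we prove it for almost all primes and with a sharp cut-off, in the whole range if $k=3$ or $4$ and in part of the range if $k\geq5$. We deduce that for almost all primes $q$ the eighth moment of the Dirichlet $L$-functions modulo $q$, taken over any fixed segment of the critical line, has the conjectured asymptotic. For the sixth moment our method is unconditional and saves a power.
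\end{abstract}

\section{-\hspace{5mm}Introduction}

Write $d_k(n)$ for the $n$-th Dirichlet coefficient of $\zeta(s)^k$. For a prime $q$, the variance of $d_k(n)$ over the reduced residue classes is
\[ V_x(q)=\sum_{a=1}^{q-1}\Bigg|\sum_{\substack{n\leq x\\ n\equiv a(q)}}d_k(n)-\frac1{q-1}\sum_{\substack{n\leq x\\ q\nmid n}}d_k(n)\Bigg|^2=\frac1{q-1}\sum_{\chi\neq\chi_0}\Big|\sum_{n\leq x}d_k(n)\chi(n)\Big|^2 .\]
Keating, Rodgers, Roditty-Gershon and Rudnick \cite{krrr} conjectured (see also \cite{rs}) that if $x=q^c$ with $0<c<k$ then
\begin{equation}\label{conj}
V_x(q)=\big(a_k\gamma_k(c)+o(1)\big)\,x(\log q)^{k^2-1}.
\end{equation}
Here $a_k=\prod_p(1-1/p)^{k^2}\sum_{j\geq0}d_k(p^j)^2p^{-j}$ and, with $G$ the Barnes function,
\[ \gamma_k(c)=\frac1{k!\,G(k+1)^2}\int_{[0,1]^k}\delta(y_1+\dots+y_k-c)\prod_{i<j}(y_i-y_j)^2\,d\mathbf y .\]
The integral of $\gamma_k$ is the conjectured constant in the $2k$-th moment of $L(s,\chi)$, namely $42/9!$ for $k=3$ and $24024/16!$ for $k=4$. So \eqref{conj} refines the moment conjecture for a single modulus, and that conjecture is known only as far as the fourth moment \cite{hb4,young}.

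For $k=2$ the variance was evaluated by Lau and Zhao \cite{lz}. For general $k$ the range $c<1$ is easy, since only diagonal terms occur, and with a smooth cut-off the dual range $c>k-1$ is due to Kowalski and Ricotta \cite{kr} and Nguyen \cite{nguyen}. In between, all asymptotic formulas we know of need an average over the modulus. Rodgers and Soundararajan \cite{rs} proved a smoothed and averaged form of \eqref{conj} for $c<1+2/k$, and for $c<2$ on the Generalised Riemann Hypothesis (GRH). Parry \cite{parry} treated the sharp cut-off, again on average, for $c$ close to $1$. In the same way the sixth moment was evaluated by Conrey, Iwaniec and Soundararajan \cite{cis}, and the eighth by Chandee and Li \cite{cl} on GRH and by Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{clmr} unconditionally. These three papers average over all $q\leq Q$ and over a short piece of the critical line. Like \cite{rs}, they replace $q$ by the complementary divisor in $q\mid m-n$, and for this $q$ must carry a smooth weight. They do not say whether a typical modulus behaves like the average.

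We show that a typical prime does. Say that a statement about $q\to\infty$ holds \emph{for almost all primes} if it holds along a set which omits $O(Qe^{-\sqrt{\log Q}})$ of the primes up to $Q$.

\begin{theorem}\label{variance}
Assume GRH, let $k\geq3$ and put $c_k=\min\{2,k/(k-2)\}$. Then for almost all primes $q$ the formula \eqref{conj} holds uniformly for $c\in[0,c_k]\cup[k-c_k,k]$. In particular, for $k=3$ and $k=4$ it holds uniformly for $1\leq x\leq q^k$.
\end{theorem}

\begin{theorem}\label{eighth}
Assume GRH and let $I$ be a bounded interval. Then for almost all primes $q$
\[ \frac1{q-1}\sum_{\chi\neq\chi_0}\int_I|L(\tfrac12+it,\chi)|^8dt\sim24024\,a_4\,|I|\,\frac{(\log q)^{16}}{16!}.\]
\end{theorem}

Only GRH for Dirichlet $L$-functions is meant. A proof of it has recently been announced, see \cite{liu}; we have not checked that work and keep GRH as a hypothesis. For the sixth moment we need no hypothesis and we get all the lower order terms. Let $\mathcal H$ be the class of functions which are holomorphic on $|\Re s|\leq1/10$ and decay there faster than any power of $|s|$.

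\begin{theorem}\label{sixth}
There is an $\eta>0$ such that, given $h\in\mathcal H$, all but $O(Q^{1-\eta})$ primes $q\leq Q$ satisfy
\[ \frac1{q-1}\sum_{\chi\neq\chi_0}\int_{\mathbb R}|L(\tfrac12+it,\chi)|^6|h(it)|^2dt=P_h(\log q)+O(q^{-\eta}),\]
where $P_h$ is the polynomial of degree $9$ predicted in \cite{cfkrs}.
\end{theorem}

We do not reach every prime, we do not remove the integral over $t$, and for $k\geq5$ the middle range of $c$ stays open.

The closest earlier result of this type concerns the variance of the primes, which Friedlander and Goldston \cite{fg} evaluated on GRH for almost all $q>x^{3/4+\epsilon}$, that is for $c<4/3$. Theorem \ref{eighth} needs every $c<2$, and we get there as follows. Let $\Delta_\ell$ be the error in the conjectured formula for the $2k$-th moment with shifts $\alpha_i,\beta_j$ and twist $\chi(\ell)$. We show that, for most $q$ and on average over small primes $p$, this error behaves like a Hecke eigenfunction:
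\[ \sqrt p\,\Delta_p\approx(p^{-\beta_1}+\dots+p^{-\beta_k})\Delta_1 .\]
The functional equation exchanges $\beta_1$ with $-\alpha_1$. This preserves the error but changes the eigenvalue. Comparing the two relations shows that the error is unchanged when the sums are shortened by a factor $p$, and after boundedly many such steps only diagonal terms are left.

The eigenfunction property comes from the circle method together with an inverse theorem, Lemma \ref{inverse}, for sparse sets of frequencies. Closed walks were used in this way by Matom\"aki, Radziwi\l\l\ and Tao \cite{mrt} in their work on Fourier uniformity, and the idea of lifting the frequencies to a higher scale through fixed primes is Walsh's \cite{walsh}. Alternating a functional equation with multiplication by primes recalls Heath-Brown's quadratic large sieve \cite{hbq}. Our calculation of the main terms is a version of those in \cite{btb,cis,ck}.

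\section{-\hspace{5mm}Lemmas}

The first four lemmas are about arbitrary sequences and use no $L$-functions.

\begin{notation}\label{n1}\rm
Let $Q$ be large and $P=Q^\varpi$ with $\varpi>0$ small and fixed. In sums, $q$ and $p$ run over the primes in $(Q,2Q]$ and $(P,2P]$. Implied constants may depend on $k$ and $\varpi$, and so may the constant $\eta>0$, which can change from line to line. We write $\lesssim$ for $\ll_\epsilon Q^\epsilon$, and call a quantity negligible if it is $O_C(Q^{-C})$ for every $C$. Put
\[ \Av(E_q)=\frac1Q\sum_q|E_q|,\qquad \hat f(\theta)=\sum_nf(n)e(n\theta),\qquad \Phi_q(h)=1_{q|h}-\frac1q-1_{h=0},\]
and note that $\Phi_q(ph)=\Phi_q(h)$. Let $X$ be an integer with $Q\leq X\leq Q^2/P^{10}$ and put $D=X/Q$. The \emph{cell} of $\xi\in X^{-1}\mathbb Z/\mathbb Z$ is $[\xi,\xi+1/X)$. For $r\in\mathbb N$ and $T\geq1$ let
\[ \mathfrak F(r,T)=\{a/r+\lambda:\ (a,r)=1,\ |\lambda|\leq T/X\}\subseteq\mathbb R/\mathbb Z .\]
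A \emph{Farey set of cost at most $N$} is a union of sets $\mathfrak F(r,T)$ with $\sum rT\leq N$.\hfill$\blacksquare$
\end{notation}

\begin{lemma}\label{dil}
If the $u_p$ are functions on $\mathbb R/\mathbb Z$ of total variation $Q^{O(1)}$ then
\[ \int_0^1\Big|\sum_pu_p(p\theta)\Big|^2d\theta\ll\sum_p\|u_p\|_2^2+\Big|\sum_p\int_0^1u_p\Big|^2+Q^{-10}.\]
\end{lemma}
\begin{proof}
With an acceptable error we may truncate the Fourier series of each $u_p$ at $Q^{O(1)}$. A non-zero integer of size $Q^{O(1)}$ is divisible by $O(1)$ of the primes $p$, so the claim follows from Parseval's identity.
\end{proof}

Next is the inverse theorem. Choose for each point of a sparse set one preimage under multiplication by each $p$. The lemma says that these preimages rarely meet, unless the set has an arithmetic reason for it.

\begin{lemma}\label{inverse}
There is a $C=C(\varpi)\geq1$ with the following property. Let $\log Q\leq K\leq P^{1/C}$ and let $\mathcal B\subseteq X^{-1}\mathbb Z/\mathbb Z$ have $N\leq X/P^2$ elements. For each $\xi\in\mathcal B$ and each $p$ let $\sigma_p(\xi)\in\mathbb R/\mathbb Z$ satisfy $p\sigma_p(\xi)=\xi$. Suppose that at least $NP^2/K$ quadruples $(\xi,p,\xi',p')$ satisfy
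\[ \|\sigma_p(\xi)-\sigma_{p'}(\xi')\|\leq1/PX .\]
Then some Farey set of cost at most $K^CN$ contains at least $N/K^C$ points of $\mathcal B$.
\end{lemma}
\begin{proof}
Call these quadruples \emph{collisions}. A collision has
\begin{equation}\label{coll}
\|p'\sigma_p(\xi)-\xi'\|\leq2/X\qquad\text{and}\qquad\|p'\xi-p\xi'\|\leq4P/X,
\end{equation}
so $\xi,p,p'$ leave $O(1)$ choices for $\xi'$. We discard the $O(NP)$ collisions with $p=p'$.

\emph{Pruning.} Call $(\xi,p)$ \emph{crowded} if more than $K^3$ points $\xi''\in\mathcal B$ have $\|p\xi''-p\xi\|\leq16P/X$. Let $u_p$ be the indicator function of the $2P/X$-neighbourhood of $\{p\xi:(\xi,p)\text{ crowded}\}$. Then $\sum_p\int u_p\ll NP^2/XK^3\leq1$. If $(\xi,p)$ is crowded then $u_p(p\theta)=1$ on the cell of $\xi$, so Lemma \ref{dil} gives
\[ \sum_\xi\#\{p:(\xi,p)\text{ crowded}\}^2\ll NP^2/K^3 .\]
Hence there are $O(NP/K^{3/2})$ crowded pairs. We discard the $O(NP^2/K^{3/2})$ collisions in which $(\xi,p')$ or $(\xi',p)$ is crowded.

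\emph{Lifting.} Take the least $j$ with $P^{2j}\geq Q^3$, put $H=(2P)^{2j}$, and take the least $s$ with $P^s\geq Q^{10}H^2$. Both $j$ and $s$ are $O(1)$. There are $\gg NP/K$ pairs $(\xi,p')$ which occur in the remaining collisions with $\gg P/K$ different $p$. By averaging we can fix distinct primes $p_1,\dots,p_s$ such that $\gg NP/K^{s+1}$ pairs $(\xi,p')$ occur in a collision $(\xi,p_i,\xi_i,p')$ for every $i$. For each such pair choose the $\xi_i$ and join $\xi$ to the tuple $(\xi_1,\dots,\xi_s)$ by an edge labelled $p'$. This defines a bipartite multigraph. By \eqref{coll} and the pruning, at most $NK^{3s}$ tuples occur, and at each tuple a given label occurs at most $K^3$ times.

Put $m=p_1\cdots p_s$ and $\tilde X=mX$. By the Chinese remainder theorem each $\xi\in\mathcal B$ has a lift $\tilde\xi\in\mathbb R/\mathbb Z$ with $(m/p_i)\tilde\xi=\sigma_{p_i}(\xi)$ for all $i$, and then $m\tilde\xi=\xi$. If $\xi$ and $\xi''$ are joined to the same tuple, with labels $p'$ and $p''$, we claim that
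\begin{equation}\label{lifted}
\|p'\tilde\xi-p''\tilde\xi''\|\leq8P/\tilde X .
\end{equation}
Indeed, by \eqref{coll} the difference $y=p'\tilde\xi-p''\tilde\xi''$ has $\|(m/p_i)y\|\leq4/X$ for all $i$. So $y$ is within $8P/\tilde X$ of some $b/m$. Then $\|b/p_i\|\leq12/X$ for all $i$, which forces $m\mid b$.

Call $\xi$ \emph{rational} if there is a reduced fraction $a/r$ such that $rT\leq Q^2$, where $T=1+\tilde X\|\tilde\xi-a/r\|$. The fraction is then unique modulo $1$. At each rational $\xi$ delete the $O(1)$ edges whose label divides $r$. Next delete vertices of degree less than $d=P/K^{4s+2}$ until none remain. At least half of the edges survive, and so do $\gg N/K^{s+1}$ points of $\mathcal B$.

\emph{Closed walks.} Fix a surviving $\xi$, and let $n(\xi)\leq N$ be the number of endpoints of walks of length $2j$ from $\xi$. By Cauchy's inequality at least $d^{4j}/n(\xi)$ closed walks of length $4j$ start at $\xi$. For such a walk let $h_1$ and $h_2$ be the products of the labels on the odd and on the even steps. Repeated use of \eqref{lifted} gives $\|(h_1-h_2)\tilde\xi\|\ll H/\tilde X$. Each pair $(h_1,h_2)$ comes from $O(K^{6j})$ walks. So
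\[ \#\{|h|\leq H:\ \|h\tilde\xi\|\ll H/\tilde X\}\geq\frac H{n(\xi)K^{O(1)}}\geq Q .\]
Regard $\tilde\xi$ as a real number. If $h,h'$ are in this set and $b,b'$ are the integers nearest to $h\tilde\xi,h'\tilde\xi$, then $hb'-h'b\ll H^2/\tilde X$, so $hb'=h'b$. Thus all the $(h,b)$ are multiples of one primitive vector $(r,a)$. The largest $|h|$ is $\gg rH/n(\xi)K^{O(1)}$, and so both $r$ and $r\tilde X|\tilde\xi-a/r|$ are at most $n(\xi)K^{O(1)}$. Hence every surviving $\xi$ is rational, with
\begin{equation}\label{rT}
rT\leq K^{O(1)}n(\xi).
\end{equation}

In \eqref{lifted} we now have $\|p'a/r-p''a''/r''\|<Q^{-4}$, so these two fractions agree modulo $1$. As $p'\nmid r$ and $p''\nmid r''$ we get $r=r''$, and then \eqref{lifted} gives $T\asymp T''$. So all the points counted by $n(\xi)$ have the same $r$ as $\xi$ and a comparable $T$. Round each $T$ up to a power of $2$ and sum \eqref{rT} over the distinct pairs $(r,T)$, using one $\xi$ for each. This gives $\sum rT\leq K^{O(1)}N$. Finally $\xi=m\tilde\xi\in\mathfrak F(r/(r,m),T)$.
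\end{proof}

Now we bring in the moduli, with arbitrary signs. Fix a smooth even $\omega:\mathbb R\to[0,1]$ which is $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. Put $X_1=4PX$. For real $\nu_q$ with $|\nu_q|\leq1$ define the real even functions
\[ F(\theta)=\frac1Q\sum_q\nu_q\sum_h\Phi_q(h)\,\omega\Big(\frac h{X_1}\Big)e(h\theta),\qquad F_p(\theta)=\frac1p\sum_{b(p)}F\Big(\frac{\theta+b}p\Big),\]
and $G_p(\theta)=F(\theta)-F_p(p\theta)$. Thus $G_p$ is the part of $F$ with $p\nmid h$.

\begin{lemma}\label{mult}
(A) We have $F\ll1$ and $\|F\|_2^2\ll PX/Q^2$. If $f$ and $g$ are supported on $[-2PX,2PX]$ then
\[ \Av\Big(\sum_{m,n}f(m)g(n)\Phi_q(m-n)\Big)\ll\int_0^1|\hat f(\theta)\hat g(-\theta)|\,d\theta .\]
(B) If $\max\{r,X\|r\xi\|\}>P^2D$ for all $r\in\mathbb N$ then
\[ \sum_p\sum_{b(p)}\ \sup_{0\leq\theta-\xi\leq1/X}\Big|G_p\Big(\frac{\theta+b}p\Big)\Big|^2\lesssim P .\]
\end{lemma}
\begin{proof}
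\textbf{(A)} Poisson summation gives
\begin{equation}\label{poisson}
F(\theta)=\frac1Q\sum_q\nu_q\Big(\frac1q\sum_{\substack{a\in\mathbb Z\\ q\nmid a}}\int_{\mathbb R}\omega\Big(\frac y{X_1}\Big)e\Big(y\Big(\theta-\frac aq\Big)\Big)dy-1\Big).
\end{equation}
The fractions $a/q$ are $1/4Q^2$ apart and $X_1\leq Q^2$, so $F\ll1$. Every Fourier coefficient of $F$ is $\ll1/Q$, which bounds $\|F\|_2$. For the last claim let the $\nu_q$ be the signs of the real, or of the imaginary, parts of the sums in question.

\textbf{(B)} Put $(\theta+b)/p$ in \eqref{poisson} and rename $ap-bq$ as $a$. This gives
\[ G_p\Big(\frac{\theta+b}p\Big)=\frac1Q\sum_q\frac{\nu_q}q\sum_{q\nmid a}\big(p1_{p|a+bq}-1\big)\int_{|y|\leq8X}\omega\Big(\frac{py}{X_1}\Big)e\Big(y\Big(\theta-\frac aq\Big)\Big)dy .\]
With a negligible error we restrict $(q,a)$ to the parallelogram $\mathcal R$ given by $|q|\leq2Q$ and $|a-q\xi|\leq Q^{1+\epsilon}/X$, whose area is $|\mathcal R|\asymp Q^{2+\epsilon}/X$. After Minkowski's inequality in $y$ it is enough to show, for $|c(q,a)|\leq1$, that
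\begin{equation}\label{two}
\sum_p\sum_{b(p)}\Big|\sum_{(q,a)\in\mathcal R}c(q,a)\sum_{l=1}^{p-1}e\Big(\frac{l(a+bq)}p\Big)\Big|^2\ll P|\mathcal R|^2 .
\end{equation}
Let $\lambda_1\leq\lambda_2$ be the successive minima of $\mathcal R$. The assumption on $\xi$ gives $\lambda_1\gg P^2DQ^{-1-\epsilon}$, so $\lambda_2\ll1/\lambda_1|\mathcal R|\ll P^{-2}$. In a reduced basis of $\mathbb Z^2$ the integer points of $\mathcal R$ therefore lie in a rectangle with sides $\gg P^2$ and area $\ll|\mathcal R|$. In any basis the frequencies $(lb/p,l/p)$ are distinct points of order $p$, so they are $\gg P^{-2}$ apart. Now \eqref{two} follows from Cauchy's inequality in $l$ and the two-dimensional large sieve.
\end{proof}

The next lemma is the heart of the paper. Lemmas \ref{dil} and \ref{mult} (A) alone would give the bound $P^{1/2}$.

\begin{lemma}\label{comm}
Let $f$ and $g$ be supported on $0<|n|\leq X$ with $\|f\|_2,\|g\|_2\leq1$, and let $|c_p|\leq1$. Suppose that $\int_{\mathcal U}|\hat f|^2\leq1/P$ for every Farey set $\mathcal U$ of cost at most $P^5D^2$. Then
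\[ \Av\Big(\sum_pc_p\sum_{\substack{m,n\\ p\nmid n}}f(m)g(n)\Phi_q(pm-n)\Big)\ll P^{1/2}Q^{-\eta}.\]
\end{lemma}
\begin{proof}
Put $K=P^{1/13C}$ with $C$ as in Lemma \ref{inverse}. After choosing the signs $\nu_q$ and removing $\hat g$ by Cauchy's inequality, it is enough to show that
\begin{equation}\label{goal}
\int_0^1\Big|\sum_pc_p\hat f(p\theta)G_p(\theta)\Big|^2d\theta\lesssim\frac PK .
\end{equation}

We first remove the small values of $G_p$. Write $y\omega(y)=\int\varphi(t)e(ty)dt$ with $\varphi$ a Schwartz function, so that
\[ G_p(\theta)\,\omega(KG_p(\theta))=\frac1K\int_{\mathbb R}\varphi(t)\,e(tKF(\theta))\,e(-tKF_p(p\theta))\,dt .\]
The range $|t|>Q$ is negligible, and the first exponential does not depend on $p$. Apply Lemma \ref{dil} to $u_p=c_p\hat f\,e(-tKF_p)$. Since $\int\hat f=0$ we have $\int u_p\ll|t|K\|F\|_2\ll|t|KP^{-4}$. So this part of $G_p$ contributes $O(P/K^2)$ to \eqref{goal}.

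The rest of $G_p$ is bounded and vanishes unless $|G_p|>1/K$. Call $(\xi,p,b)$ \emph{marked} if $|G_p((\theta+b)/p)|>1/K$ for some $\theta$ in the cell of $\xi$. It remains to bound the mean square of
\begin{equation}\label{marked}
\sum_{(\xi,p,b)\text{ marked}}|\hat f(p\theta)|\,1_{[0,1/pX)}\Big(\theta-\frac{\xi+b}p\Big).
\end{equation}
The cells of those $\xi$ which fail the assumption of Lemma \ref{mult} (B) lie in a Farey set $\mathcal U$ of cost $\ll P^4D^2$, whose measure is $\ll P^{-6}$. By Lemma \ref{dil} with $u_p=|\hat f|1_{\mathcal U}$ they contribute $O(1)$. By Lemma \ref{mult} (B) each other $\xi$ lies in at most $K^3P$ marked triples. For each $p$ the large sieve shows that the number of $\xi$ in marked triples is $\ll K^2X_1\|G_p\|_2^2\ll K^2P^2D^2$. So altogether $O(K^2P^3D^2)$ points $\xi$ occur. Their cells have measure at most $P^{-6}$, which makes the second term of Lemma \ref{dil} harmless in what follows.

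Sort these $\xi$ into classes according to the integral of $|\hat f|^2$ over the cell. Integrals below $Q^{-10}$ can be ignored, so it is enough to treat one class $\mathcal B$ of $N$ points for which this integral lies in $(V,2V]$. We have $NV\leq1$. If $NV\leq1/K$ then Lemma \ref{dil} bounds the contribution by $O(P/K)$, so suppose that $NV>1/K$.

At most $NP/K^2$ pairs $(\xi,p)$ have more than $K^5$ marked $b$, and by Lemma \ref{dil} they contribute $O(P/K^2)$. The remaining part of \eqref{marked} is majorised by a sum of at most $K^5$ functions of the form
\[ \sum_{\xi\in\mathcal B}\sum_p|\hat f(p\theta)|\,1_{[0,1/pX)}(\theta-\sigma_p(\xi)),\qquad p\sigma_p(\xi)=\xi .\]
The mean square of such a function is at most $2V/P$ times the number of collisions. By our assumption on $\hat f$, a Farey set of cost at most $NP$ contains at most $1/PV<NK/P$ points of $\mathcal B$, since covering their cells only doubles the cost. So Lemma \ref{inverse}, with $K^{12}$ in place of $K$, shows that there are fewer than $NP^2/K^{12}$ collisions. The contribution is $\ll K^{10}\cdot NVP/K^{12}\leq P/K^2$, and \eqref{goal} follows.
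\end{proof}

We turn to the moments and their conjectured main terms.

\begin{notation}\label{n2}\rm
Either assume GRH and put $\vartheta=0$, or assume only that $k=3$ and put $\vartheta=3/8$. In both cases, for $T\geq1$,
\begin{align}
\sideset{}{^*}\sum_{\psi(r)}\int_{-T}^T|L(\tfrac12+it,\psi)|^{2k}dt&\ll(rT)^{1+\vartheta+\epsilon},\label{hyp}\\
\sum_q\sum_{\chi\neq\chi_0}|L(\tfrac12+it,\chi)|^{2k}&\lesssim Q^2(1+|t|)^3,\label{ls}
\end{align}
where the star means primitive characters. For $k=3$, \eqref{hyp} follows from the fourth moment \cite[Theorem 10.1]{mont} and the bound $L(\frac12+it,\psi)\ll(r(1+|t|))^{3/16+\epsilon}$ of \cite{hbh}, and \eqref{ls} follows from \cite[Theorem 7.34]{ik}. Put $c_0=(2+2\vartheta)/(1+2\vartheta)$, which is $2$ or $11/7$.

Fix a parity $\mathfrak a\in\{0,1\}$. For $A=(\alpha_1,\dots,\alpha_k)$, $B=(\beta_1,\dots,\beta_k)$ and $\ell=1$ or $\ell=p$ define
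\begin{gather*}
M_\ell(A,B)=\frac2{q-1}\sum_{\substack{\chi\neq\chi_0\\ \chi(-1)=(-1)^{\mathfrak a}}}\chi(\ell)\prod_{i=1}^kL(\tfrac12+\alpha_i,\chi)L(\tfrac12+\beta_i,\overline\chi),\\
\XX(s)=\Big(\frac q\pi\Big)^{-s}\frac{\Gamma((\frac12-s+\mathfrak a)/2)}{\Gamma((\frac12+s+\mathfrak a)/2)},\qquad Z_\ell(A,B)=\sum_{\ell m=n}\frac{\tau_A(m)\tau_B(n)}{\sqrt{mn}},
\end{gather*}
where $\sum\tau_A(n)n^{-s}=\prod\zeta(s+\alpha_i)$. All shifts will have real part in $(-1/4,1/4)$. There $Z_\ell$ continues as $\prod_{i,j}\zeta(1+\alpha_i+\beta_j)$ times an absolutely convergent Euler product. The prediction of \cite{cfkrs} for $M_\ell$, ignoring the Euler factor at $q$, is
\[ \mathcal M_\ell(A,B)=\sum_{\substack{S\subseteq A,\ S'\subseteq B\\ |S|=|S'|}}\ \prod_{s\in S\cup S'}\XX(s)\cdot Z_\ell\big((A\setminus S)\cup-S',\,(B\setminus S')\cup-S\big).\]
Its terms with $|S|=j$ are the \emph{$j$-swap terms}. Put $\Delta_\ell=M_\ell-\mathcal M_\ell$.

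A \emph{weight of length $Y>0$} is a smooth function $w$ supported on $y\asymp Y$ with $y^jw^{(j)}(y)\lesssim_j1$. Its Mellin transform $\tilde w(it)$ decays rapidly beyond $|t|\lesssim1$, and within that range $w(y)y^{it}$ is again a weight; we truncate Mellin integrals accordingly without comment. A \emph{box} $\mathbf w$ consists of weights $w_i,w_i'$ of lengths $Y_i,Y_i'$ for $1\leq i\leq k$, independent of $p$ and $q$. Its \emph{total lengths} are $Y=\prod Y_i$ and $Y'=\prod Y_i'$. Integrating over the imaginary axes, put
\[ \langle\mathcal G,\mathbf w\rangle=\frac1{(2\pi i)^{2k}}\int\mathcal G(A,B)\prod_{i=1}^k\tilde w_i(\alpha_i)\tilde w_i'(\beta_i)\,dA\,dB .\]
\hfill$\blacksquare$
\end{notation}

\begin{lemma}\label{recipe}
(A) The function $\mathcal M_\ell$ is holomorphic, and the sum of its $j$-swap terms has poles only where some $\alpha_i+\beta_{i'}=0$. With $A^*=(-\beta_1,\alpha_2,\dots,\alpha_k)$ and $B^*=(-\alpha_1,\beta_2,\dots,\beta_k)$,
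\[ \Delta_\ell(A,B)=\XX(\alpha_1)\XX(\beta_1)\Delta_\ell(A^*,B^*).\]
(B) For any box, $\Av\langle\Delta_\ell,\mathbf w\rangle\lesssim\prod_i\big(\min\{1,Y_i\}\min\{1,Y_i'\}\big)^{1/10}$.
\end{lemma}
\begin{proof}
\textbf{(A)} Since $\XX(s)\XX(-s)=1$, the function $\mathcal M_\ell\prod_i\XX(-\beta_i)$ is symmetric in the $2k$ entries of $(A,-B)$. By the functional equation of $L(s,\chi)$ so is $M_\ell\prod_i\XX(-\beta_i)$, and the identity follows. The only possible singularities are simple poles where two entries coincide, and a symmetric function cannot have these. The same argument applies to the sum of the $j$-swap terms, which is symmetric in $A$ and in $B$.

\textbf{(B)} We have $\Av\langle M_\ell,\mathbf w\rangle\lesssim1$ by \eqref{ls} and H\"older's inequality. Also $\langle M_\ell,\mathbf w\rangle=0$ if one of the weights is supported in $(0,1)$. For $\mathcal M_\ell$, move the variables whose lengths are less than $1$ to the line with real part $1/10$. To bound $\mathcal M_\ell$ near the poles of its terms, here and later, shift the entries of $(A,-B)$ by $z,2z,\dots,2kz$ and use the maximum principle on a circle $|z|\asymp1/\log Q$ which keeps away from the poles.
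\end{proof}

The next two lemmas deal with the major arcs. Fix $\delta>0$, take $\varpi$ small in terms of $\delta$, and suppose that $X\leq Q^{c_0-\delta}$. Put $R=DQ^{\delta/10}$, so that
\begin{equation}\label{R}
R^{2+2\vartheta}\leq XQ^{-\delta/2}.
\end{equation}
Let $A$ consist of distinct purely imaginary numbers $\lesssim1$, and let $W$ be a weight supported in $[X/P^{100},X]$. Write $W_{\mathfrak a}(y)=\sgn(y)^{\mathfrak a}W(|y|)|y|^{-1/2}$. With $c_r(n)$ Ramanujan's sum, define
\[ \rho_\alpha(r)=\operatorname*{Res}_{s=1-\alpha}\frac1{\phi(r)}\sum_{n\geq1}\frac{\tau_A(n)c_r(n)}{n^s},\qquad\rho(r,y)=\sum_{\alpha\in A}\rho_\alpha(r)|y|^{-\alpha}.\]
For a \emph{level} $R'\in[R,2PR]$ put
\[ f(n)=\tau_A(|n|)W_{\mathfrak a}(n),\qquad f^\sharp(n)=W_{\mathfrak a}(n)\sum_{r\leq R'}c_r(n)\rho(r,n),\qquad f^\flat=f-f^\sharp .\]
By Poisson summation
\begin{equation}\label{sharp}
\hat f^\sharp(\theta)=\sum_{r\leq R'}\sum_{\substack{b\in\mathbb Z\\(b,r)=1}}I_r\Big(\theta-\frac br\Big),\qquad I_r(\lambda)=\int_{\mathbb R}W_{\mathfrak a}(y)\rho(r,y)e(\lambda y)\,dy .
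\end{equation}

\begin{lemma}\label{mass}
We have $\|f^\sharp\|_2\lesssim1$, and $\hat f^\sharp$ is negligible outside $\mathfrak M=\bigcup_{r\leq R'}\mathfrak F(r,P^{200}R'/r)$. If $\mathcal U$ is either $\mathfrak M$ or a Farey set of cost at most $P^5D^2$ then
\[ \int_{\mathcal U}|\hat f^\flat|^2\ll Q^{-\delta/10}.\]
\end{lemma}
\begin{proof}
For $(a,r)=1$ we have $e(an/r)=\phi(r)^{-1}\sum_{\psi(r)}\psi(a)c_\psi(n)$, where $c_\psi(n)=\sum_{b(r)}\overline\psi(b)e(bn/r)$. If $\psi$ is induced by the primitive character $\psi^*$ modulo $r/l$, with Gauss sum $\tau(\psi^*)$, then
\[ c_\psi(n)=\tau(\overline{\psi^*})\sum_{d|(n,l)}d\,\mu(l/d)\overline{\psi^*}(l/d)\psi^*(n/d).\]
Hence $\mathcal D_\psi(s)=\sum\tau_A(n)c_\psi(n)n^{-s}$ equals $\prod L(s+\alpha_i,\psi^*)$ times a function which is holomorphic and $\ll r^\epsilon\max\{1,r^{1-\Re s}\}$ when $\Re s=1/2$, and for principal $\psi$ when $\Re s\geq1/2$. Writing $\rho(r,y)$ as an integral round a thin rectangle containing the poles, we get $y^j\partial_y^j\rho(r,y)\lesssim_jr^{\epsilon-1}$ on the support of $W_{\mathfrak a}$, however close the $\alpha_i$ are. So $\int|I_r|^2\lesssim r^{-2}$, and $I_r(\lambda)$ is negligible for $|\lambda|>P^{101}/X$. With $|c_r(n)|\leq(r,n)$ this gives the first two claims.

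Now apply Mellin inversion to the terms $n>0$ of $\hat f(a/r+\lambda)$ and move to the critical line. The poles give the part $y>0$ of $I_r(\lambda)$. For $|\lambda|\leq T/X$ what is left is, with a negligible error,
\[ \frac1{\phi(r)}\sum_{\psi(r)}\psi(a)\int_0^\infty W(y)e(\lambda y)\Big(\frac1{2\pi}\int_{|t|\leq TQ^\epsilon}\mathcal D_\psi(\tfrac12+it)y^{it}dt\Big)\frac{dy}y .\]
The terms $n<0$ are the same. Orthogonality in $a$, Plancherel's theorem in $\lambda$ and in $\log y$, and \eqref{hyp} give
\begin{equation}\label{onearc}
\sum_{\substack{a(r)\\(a,r)=1}}\int_{|\lambda|\leq T/X}\Big|\hat f\Big(\frac ar+\lambda\Big)-I_r(\lambda)\Big|^2d\lambda\lesssim\frac{P^{100}(rT)^{1+\vartheta}}X .
\end{equation}
By \eqref{R}, on each arc of $\mathfrak M$ only one term of \eqref{sharp} is not negligible. So \eqref{onearc} and \eqref{R} settle the case $\mathcal U=\mathfrak M$. Outside $\mathfrak M$ we may replace $\hat f^\flat$ by $\hat f$ and use \eqref{onearc} on each $\mathfrak F(r,T)$ in $\mathcal U$. There $I_r$ is negligible if $r\leq R'$. The $I_r$ with $r>R'$ contribute $\lesssim\sum1/r\leq P^5D^2/R^2=P^5Q^{-\delta/5}$.
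\end{proof}

Define $g$, $\rho'_\beta$ and $I_r'$ in the same way from shifts $B$ and a weight $W'$, and write
\[ \{\mathcal G\}=\frac1{(2\pi i)^2}\iint\mathcal G(A+z,B+z')\tilde W(z)\tilde W'(z')\,dz\,dz' .\]

\begin{lemma}\label{main}
Take $f^\flat$ at level $R$. Then for $\ell=1$ or $\ell=p$
\[ \Av\Big(\{\Delta_\ell\}-\frac12\sum_{m,n}f^\flat(m)g(n)\Phi_q(\ell m-n)\Big)\ll P^{-2}.\]
\end{lemma}
\begin{proof}
Evaluate $\{\mathcal M_\ell\}$ on the lines $\Re z=\Re z'=1/10$. The terms with two or more swaps are $\lesssim(X/Q^2)^{1/5}\leq Q^{-\delta/5}$. By orthogonality
\begin{equation}\label{orth}
\{M_\ell\}=\frac12\sum_mf(m)g(\ell m)+\frac12\sum_{m,n}f(m)g(n)\Phi_q(\ell m-n)+O(XQ^{\epsilon-2}),
\end{equation}
where the error accounts for the multiples of $q$ and for replacing $1/(q-1)$ by $1/q$. The first sum is the $0$-swap term. So we must show that $f^\sharp$ contributes the $1$-swap terms to the second.

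Take $g^\sharp$ at level $\ell R$. As $\hat f^\sharp(\ell\theta)$ is negligible outside the set $\mathfrak M$ of that level, Lemmas \ref{mult} (A) and \ref{mass} let us replace $g$ by $g^\sharp$ with an average error $\lesssim Q^{-\delta/20}$. With $\Psi(\theta)=\hat f^\sharp(\ell\theta)\hat g^\sharp(-\theta)$ we are left with
\[ \frac1{2q}\sum_{a=1}^{q-1}\Psi\Big(\frac aq\Big)-\frac12\int_0^1\Psi .\]
Put $r_\ell=r/(r,\ell)$ and $\Psi_r(\lambda)=I_{r_\ell}(\ell\lambda)I_r'(-\lambda)$, an even function. By \eqref{sharp} and \eqref{R}, $\Psi(\theta)$ is up to a negligible error the sum of $\Psi_r(\theta-b/r)$ over the reduced fractions with $r_\ell\leq R$. For these $r<q$, so $j=ar-bq$ runs through the integers coprime to $qr$. The non-zero multiples of $q$ can be included with a negligible error, and we arrive at
\begin{equation}\label{riemann}
\sum_{r_\ell\leq R}\Big(\frac1q\sum_{\substack{j\geq1\\(j,r)=1}}\Psi_r\Big(\frac j{qr}\Big)-\phi(r)\int_0^\infty\Psi_r\Big).
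\end{equation}
Write $u=\alpha+z$, $v=\beta+z'$ and $s=1-u-v$. The Mellin transforms of the cosine and sine give, for $\lambda>0$ and $\Re z=\Re z'=-1/10$,
\[ \Psi_r(\lambda)=\sum_{\alpha\in A,\ \beta\in B}\frac{\rho_\alpha(r_\ell)\rho'_\beta(r)}{(2\pi i)^2}\iint\tilde W(z)\tilde W'(z')\XX(u)\XX(v)\,\ell^{u-1/2}q^{1-s}\lambda^{-s}\,dz\,dz' .\]
The sum over $j$ turns $q^{1-s}\lambda^{-s}$ into $q\zeta(s)\phi_s(r)$, where $\phi_s(r)=\sum_{d|r}\mu(r/d)d^s$. Move both lines to real part $1/10$. The pole at $s=1$ cancels the integral in \eqref{riemann}. On the new lines we can extend the sum to all $r$ with an error $\lesssim P(D/R)^{1/5}$; here we again write the sums over $\alpha$ and $\beta$ as contour integrals. All our errors are $O(P^{-2})$ for small $\varpi$.

With $A'=A\setminus\{\alpha\}$ and $B'=B\setminus\{\beta\}$, it remains to see that
\[ \ell^{u-1/2}\zeta(s)\sum_r\rho_\alpha(r_\ell)\rho'_\beta(r)\phi_s(r)=Z_\ell\big((A'+z)\cup\{-v\},\,(B'+z')\cup\{-u\}\big).\]
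Both sides are Euler products, and the following calculation is to be read one prime at a time, where it converges absolutely. From $\tau_A(n)=n^{-\alpha}\sum_{d|n}\tau_{A'}(d)d^\alpha$ we get $\rho_\alpha(r)=\sum_{r|d}\tau_{A'}(d)d^{\alpha-1}$. Since $r_\ell\mid d$ means $r\mid\ell d$, and $\sum_{r|n}\phi_s(r)=n^s$, the left side is
\[ \ell^{u-1/2}\zeta(s)\sum_{d,e}\tau_{A'}(d)\tau_{B'}(e)\,d^{\alpha-1}e^{\beta-1}(\ell d,e)^s .\]
The right side is the sum of $\tau_{A'}(d)\tau_{B'}(e)d^{-z}e^{-z'}m^vn^u(dmen)^{-1/2}$ over $\ell dm=en$. Writing $\ell dm=en=t[\ell d,e]$ and summing over $t$ gives the same expression.
\end{proof}

We can now prove the eigenfunction property described in the introduction.

\begin{lemma}\label{hecke}
Let $\mathbf w$ be a box.

(A) If $Y,Y'\leq Q/P^{50}$ then $\Av\langle\Delta_\ell,\mathbf w\rangle\ll P^{-2}$.

(B) If $Y,Y'\leq Q^{c_0-2\delta}$, $P^{-10}\leq Y/Y'\leq P^{10}$ and $|c_p|\leq1$ then
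\[ \Av\Big(\sum_pc_p\Big\langle\frac{\Delta_p}{\sqrt p}-\frac{\tau_B(p)\Delta_1}p,\mathbf w\Big\rangle\Big)\ll Q^{-\eta}.\]
\end{lemma}
\begin{proof}
Take weights $W,W'$ of lengths $Y,Y'$ which equal $1$ on the products of the supports of the $w_i$ and of the $w_i'$. Then $\langle\mathcal G,\mathbf w\rangle=\langle\{\mathcal G\},\mathbf w\rangle$. So it is enough to prove both claims for $\{\cdot\}$, with $A$ and $B$ fixed, purely imaginary and $\lesssim1$, and we may assume their entries distinct.

\textbf{(A)} Here $q\mid\ell m-n$ forces $\ell m=n$. So $\{M_\ell\}$ is the $0$-swap term, apart from an error $\lesssim P^{-50}$ due to the principal character. On $\Re z=\Re z'=1/10$ the other terms of $\{\mathcal M_\ell\}$ are $\lesssim(YY'/Q^2)^{1/10}\leq P^{-10}$.

\textbf{(B)} By (A) we may assume $Y,Y'\geq Q/P^{60}$, and we take $X\asymp\max\{Q,Y,Y'\}$. Apply Lemma \ref{main} with $\ell=p$, multiply by $c_p/\sqrt p$ and sum. By Lemmas \ref{comm} and \ref{mass} the terms with $p\nmid n$ contribute $O(Q^{-\eta})$. In the other terms write $pn$ for $n$. We have $\Phi_q(pm-pn)=\Phi_q(m-n)$ and
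\[ g(pn)=p^{-1/2}\tau_B(p)g_p(n)+e_p(n),\]
where $g_p$ is defined like $g$ but with the weight $W'(py)$, and $e_p$ is supported on the multiples of $p$. Thus $\|e_p\|_2\lesssim1/P$, and by Lemma \ref{mult} (A) the $e_p$ contribute $\lesssim P^{-1/2}$. By Lemma \ref{main} with $\ell=1$, the sum $\frac12\sum f^\flat(m)g_p(n)\Phi_q(m-n)$ may be replaced by $\{\Delta_1\}$ formed with $p^{-z'}\tilde W'(z')$. Since $\tau_B(p)p^{-z'}=\tau_{B+z'}(p)$, this proves the claim.
\end{proof}

Next we compare this relation with its image under the functional equation. Call $c\geq1$ \emph{admissible} if
\[ c<c_0\qquad\text{and}\qquad1+c(1-2/k)<c_0 .\]
On GRH this says $c<c_k$. In the unconditional case $k=3$ it says $c<11/7$.

\begin{lemma}\label{slide}
Let $c$ be admissible and $\varpi$ small in terms of $c$. If $\mathbf w$ is a box with $Y,Y'\leq Q^c$ and $1/P\leq Y/Y'\leq P$ then $\Av\langle\Delta_1,\mathbf w\rangle\ll Q^{-\eta}$.
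\end{lemma}
\begin{proof}
Choose $\delta$ so that $c$ and $1+c(1-2/k)$ are at most $c_0-3\delta$. By symmetry we may assume that $Y_1\geq Y^{1/k}$ and $Y_1'\geq Y'^{1/k}$. We claim that
\begin{equation}\label{both}
\Av\Big(\sum_p\Big\langle p^{-\alpha_1}\Big(\frac{\Delta_p}{\sqrt p}-\frac{\tau_{E}(p)\Delta_1}p\Big),\mathbf w\Big\rangle\Big)\ll Q^{-\eta}\qquad\text{for }E=B\text{ and for }E=B^* .
\end{equation}
The factor $p^{-\alpha_1}$ replaces $w_1(y)$ by $w_1(py)$. By Mellin inversion this is an integral, of total mass $\lesssim1$, of $p^{-it}$ times weights of length $Y_1/P$ which do not depend on $p$. So the case $E=B$ is Lemma \ref{hecke} (B).

For $E=B^*$ use Lemma \ref{recipe} (A) and take $A^*,B^*$ as the variables of integration. We get the expression of Lemma \ref{hecke} (B), with $w_1$ and $w_1'$ replaced by the functions whose Mellin transforms are
\[ \tilde w_1'(-s)\XX(-s)\qquad\text{and}\qquad p^s\,\tilde w_1(-s)\XX(-s).\]
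These transforms are holomorphic for $\Re s>-1/2$. Split the two functions into smooth dyadic pieces, of lengths $\mu Q/Y_1'$ and $\mu'PQ/Y_1$ say, and use Mellin inversion on $\Re s=\pm1/3$. A piece of the first function is then an integral, of total mass $\lesssim\min\{\mu,1/\mu\}^{1/3}$, of $(q/Q)^s$ times weights independent of $p$ and $q$. The same holds for the second, with $\mu'$ and $(pq/PQ)^s$. By Lemma \ref{recipe} (B), the pieces with $\mu$ or $\mu'$ outside $[P^{-3},P^3]$ contribute $\lesssim P^{-1/2}$. The other pieces give boxes of total lengths
\[ \frac{\mu QY}{Y_1Y_1'}\qquad\text{and}\qquad\frac{\mu'PQY'}{Y_1Y_1'} .\]
These are at most $P^5Q^{1+c(1-2/k)}\leq Q^{c_0-2\delta}$ and their ratio lies in $[P^{-8},P^8]$. So Lemma \ref{hecke} (B) applies again, and \eqref{both} is proved.

Subtract the two cases of \eqref{both}. As $\tau_B(p)-\tau_{B^*}(p)=p^{-\beta_1}-p^{\alpha_1}$, we get
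\[ \Av\Big(\sum_p\frac1p\big\langle(p^{-\alpha_1-\beta_1}-1)\Delta_1,\mathbf w\big\rangle\Big)\ll Q^{-\eta}.\]
Let $\mathbf w_p$ be the box $\mathbf w$ with $w_1(py),w_1'(py)$ in place of $w_1(y),w_1'(y)$. Since $\sum_p1/p\gg1/\log Q$,
\[ \Av\langle\Delta_1,\mathbf w\rangle\leq\max_p\Av\langle\Delta_1,\mathbf w_p\rangle+O(Q^{-\eta}).\]
The box $\mathbf w_p$ has total lengths $Y/p$ and $Y'/p$, so it satisfies our assumptions too. After at most $2/\varpi$ steps we reach Lemma \ref{hecke} (A).
\end{proof}

Finally we add up the boxes. Write $M(z,z')$, $\mathcal M(z,z')$ and $\Delta(z,z')$ for the values of $M_1$, $\mathcal M_1$ and $\Delta_1$ at $A=(z,\dots,z)$, $B=(z',\dots,z')$. For $h_1,h_2\in\mathcal H$ put
\[ J(x)=\frac1{4\pi^2}\iint_{\mathbb R^2}M(it,it')h_1(it)h_2(it')x^{i(t+t')}\,dt\,dt' ,\]
and define $\mathcal J(x)$ in the same way from $\mathcal M$.

\begin{lemma}\label{sum}
Let $c$ be admissible. Then for some $\eta=\eta(k,c)>0$
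\[ \Av\Big(\sup_{x\leq q^c\text{ or }x\geq q^{k-c}}|J(x)-\mathcal J(x)|\Big)\ll_{h_1,h_2}Q^{-\eta}.\]
\end{lemma}
\begin{proof}
Lemma \ref{recipe} (A), used $k$ times, gives $\Delta(z,z')=\XX(z)^k\XX(z')^k\Delta(-z',-z)$. This replaces $x$ by $q^k/x$, and $h_1,h_2$ by two other members of $\mathcal H$ which do not depend on $q$. So we need only consider $x\leq q^c$.

Take a smooth partition of unity $\sum_{j\in\mathbb Z}w(y/2^j)=1$. For $z$ purely imaginary, and $\mathcal G$ holomorphic and of polynomial growth near the imaginary axis, we have
\[ \mathcal G(z)=\sum_j\frac1{2\pi i}\int\mathcal G(\alpha)\,\tilde w(\alpha-z)\,2^{j(\alpha-z)}\,d\alpha .\]
Using this in all $2k$ variables gives
\[ J(x)-\mathcal J(x)=\sum\frac1{(2\pi i)^2}\iint h_1(z)h_2(z')\Big(\frac xY\Big)^z\Big(\frac x{Y'}\Big)^{z'}\langle\Delta_1,\mathbf w^{z,z'}\rangle\,dz\,dz' .\]
Here the sum is over powers of two $Y_i,Y_i'$, and $\mathbf w^{z,z'}$ has the weights $w(y/Y_i)(y/Y_i)^{-z}$ and $w(y/Y_i')(y/Y_i')^{-z'}$. In each term move $z$ and $z'$ to real part $\pm1/10$, whichever is better. Put
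\[ \Omega=\max\Big\{\frac Y{Y'},\frac{Y'}Y,\frac Y{Q^c},\frac{Y'}{Q^c}\Big\}\prod_i\max\Big\{1,\frac1{Y_i}\Big\}\max\Big\{1,\frac1{Y_i'}\Big\}.\]
By Lemma \ref{recipe} (B), the supremum over $x\leq q^c$ of a term has average $\lesssim\Omega^{-1/10}$. There are $O((\log QU)^{2k})$ terms with $\Omega\leq U$, so those with $\Omega>P$ contribute $\lesssim P^{-1/10}$. To the others apply Lemma \ref{slide}, with a slightly larger admissible $c$.
\end{proof}

\section{-\hspace{5mm}Proofs of the theorems}

We treat the two parities separately and average the results. Write $\LL=\log q$. By Fourier inversion
\begin{equation}\label{planch}
\int_0^\infty J(x)\frac{dx}x=\frac1{2\pi}\int_{\mathbb R}M(it,-it)h_1(it)h_2(-it)\,dt ,
\end{equation}
and likewise for $\mathcal J$ and $\mathcal M$. Moving both lines to real part $\pm1/10$ shows that $J(x)$ and $\mathcal J(x)$ are $\ll q^{2k}\min\{x,1/x\}^{1/5}$. So with an error $O(1/q)$ we may restrict the left side of \eqref{planch} to $|\log x|\ll\LL$.

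\medskip\noindent\textbf{Theorem \ref{sixth}.} Take $k=3$ and $\vartheta=3/8$. Then $c=3/2$ is admissible, so Lemma \ref{sum} covers all $x>0$. By Markov's inequality $\sup_x|J(x)-\mathcal J(x)|\ll q^{-\eta}$ for all but $O(Q^{1-\eta})$ primes $q\leq Q$. Now use \eqref{planch} with $h_1=h$ and $h_2(s)=\overline{h(\overline s)}$. The main term is $\int\mathcal M(it,-it)|h(it)|^2dt$, averaged over the parities, and this is $P_h(\log q)$.\hfill$\square$

\medskip From now on assume GRH. Szab\'o \cite[Theorem 1]{szabo} proved that for $|t|,|t'|\leq q^{k+1}$
\[ \frac1q\sum_{\chi\neq\chi_0}|L(\tfrac12+it,\chi)L(\tfrac12+it',\chi)|^k\ll\big(\LL\,\mathfrak g(|t-t'|)\big)^{k^2/2},\]
where $\mathfrak g(y)=\min\{\LL,1/y\}$ for $y\leq10$ and $\mathfrak g(y)=\log\log y$ for larger $y$ in this range. Hence, in the same range,
\begin{equation}\label{sz}
M(it,it')\ll\frac{\LL^{k^2}}{(1+\LL|t+t'|)^{k^2/2}}+\LL^{k^2/2+1/4}.
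\end{equation}
The same bound holds for $\mathcal M$ with an extra factor $(1+|t|+|t'|)^{O(1)}$. To see this, shift the variables as in the proof of Lemma \ref{recipe} (B). A $j$-swap term then has $k^2$ zeta factors, each of size $O(\LL)$ up to such a factor, and $j^2+(k-j)^2\geq k^2/2$ of them have argument $1\pm i(t+t')+O(1/\LL)$.

We next evaluate $\mathcal J$. For fixed $t$ and fixed generic $A,B$,
\[ \LL^{-k^2}\mathcal M_1\Big(it+\frac A\LL,-it+\frac B\LL\Big)\longrightarrow a_k\sum_{|S|=|S'|}\ \prod_{s\in S\cup S'}e^{-s}\prod_{\substack{\alpha\in(A\setminus S)\cup-S'\\ \beta\in(B\setminus S')\cup-S}}\frac1{\alpha+\beta}.\]
By the maximum principle the convergence extends to all $A,B$. By the autocorrelation formula of \cite{auto}, the sum on the right is the limit as $N\to\infty$ of
\[ N^{-k^2}\int_{U(N)}\prod_i\det(1-e^{-\alpha_i/N}U)\det(1-e^{-\beta_i/N}U^{-1})\,dU .\]
By \cite[Theorem 1.5]{krrr}, the coefficient of $y^m$ in $\det(1-yU)^k$ has mean square $\gamma_k(m/N)N^{k^2-1}+O(N^{k^2-2})$. Therefore, for fixed $t$ and $y$,
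\[ \LL^{-k^2}\mathcal M(it,-it+iy/\LL)\longrightarrow a_k\int_0^k\gamma_k(c)e^{-icy}dc .\]
Put $t'=-t+y/\LL$ in the definition of $\mathcal J$. Dominated convergence and Fourier inversion give, uniformly for real $c$,
\[ \LL^{1-k^2}\mathcal J(q^c)=a_k\gamma_k(c)\cdot\frac1{2\pi}\int_{\mathbb R}h_1(it)h_2(-it)\,dt+o(1).\]

By \eqref{sz} and $k\geq3$, the function $\LL^{1-k^2}J(q^c)$ has bounded derivative in $c$. So Lemma \ref{sum}, with an admissible exponent close enough to $c_k$, gives the following. For each $h_1,h_2\in\mathcal H$ and $\epsilon>0$ there is an $\eta>0$ such that all but $O(Q^{1-\eta})$ primes $q\leq Q$ satisfy
\begin{equation}\label{limit}
\Big|\LL^{1-k^2}J(q^c)-\frac{a_k\gamma_k(c)}{2\pi}\int_{\mathbb R}h_1(it)h_2(-it)\,dt\Big|\leq\epsilon
\end{equation}
whenever $c\leq c_k$ or $c\geq k-c_k$. Below we use only countably many pairs $h_1,h_2$. Let the number of pairs grow, and $\epsilon$ tend to $0$, slowly enough with $Q$. Then for almost all primes the left side of \eqref{limit} is $o(1)$, uniformly in these $c$, for each of the pairs.

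\medskip\noindent\textbf{Theorem \ref{variance}.} Put $h(s)=1/(\frac12+s)$. For $1\leq x\leq q^k$ and $\chi\neq\chi_0$, Perron's formula and GRH give
\[ \frac1{\sqrt x}\sum_{n\leq x}d_k(n)\chi(n)=\frac1{2\pi}\int_{|t|\leq q^{k+1}}L(\tfrac12+it,\chi)^kh(it)x^{it}dt+O(1).\]
For $T\in\mathbb N$ put $h_T(s)=h(s)e^{(s/T)^2}$, which lies in $\mathcal H$. By \eqref{sz}, the integral with $h-h_T$ in place of $h$ has mean square over $\chi$
\[ \ll\LL^{k^2-1}\int_{\mathbb R}|h(it)-h_T(it)|^2dt+\LL^{k^2/2+9/4}\ll\LL^{k^2-1}\big(1/T+o(1)\big).\]
The integral with $h_T$ has mean square $J(x)+o(1)$ over each parity, where $h_1=h_2=h_T$. Since $\frac1{2\pi}\int|h_T(it)|^2dt\to1$ as $T\to\infty$, the theorem follows from \eqref{limit} and the triangle inequality.\hfill$\square$

\medskip\noindent\textbf{Theorem \ref{eighth}.} For $k=4$ the estimate \eqref{limit} covers every real $c$. Put $x=q^c$ in \eqref{planch} and use $\int\gamma_4=24024/16!$. For almost all primes we get
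\[ \int_{\mathbb R}M(it,-it)\varphi(t)\,dt=\Big(\frac{24024\,a_4}{16!}\int_{\mathbb R}\varphi+o(1)\Big)\LL^{16}\]
whenever $\varphi(t)=h_1(it)h_2(-it)$ is a Gaussian $e^{-n(t-t_0)^2}$ with $n\in\mathbb N$ and $t_0\in\mathbb Q$. Finite linear combinations of these approximate the indicator function of $I$ in $L^1$. By \eqref{sz} we have $M(it,-it)\ll\LL^{16}$ for $|t|\leq q$, and larger $t$ are negligible. The theorem follows.\hfill$\square$

\end{document}
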